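\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\pr{\mathbb{P}}
\newcommand\ex{\mathbb{E}}
\newcommand\cL{\mathcal{L}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\si{\sigma}
\newcommand\vp{\varphi}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{On harmonic maps and Goldstone modes arising from the hyperbolic sigma model}
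\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\si=\{\si_i\}_{i\in\Z^d}$, $d\ge3$, be the nearest-neighbor sigma model with spins in the hyperbolic space of dimension $n\ge2$, at an arbitrary fixed temperature. We prove that its pure phases are indexed by the points of that space. When the boundary condition $\vp$ varies on the scale $N$ of the domain $ND$, the local phase follows the harmonic map $u$ with boundary values $\vp$, and
\[
 \log\frac{Z_N^{\vp}}{Z_N^{o}}=-N^{d-2}\Bigl(\frac{\rho}{2}\int_D|du|^2\,dx+o(1)\Bigr),
\]
where $Z_N^o$ is the partition function for a constant boundary condition and $\rho$ is the effective conductance of a random network. We also show that the transverse two-point function is asymptotic to $m^2/\rho$ times the lattice Green function, $m$ being the magnetization. This settles, in the limit of vanishing field, a problem on off-diagonal decay raised by Spencer and Zirnbauer (2004).
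\end{abstract}

\section{Introduction}\label{;intro}

Let $n\ge2$ and let
\[
 \HH=\{p=(p^0,\vec p\,)\in\R^{1+n};\ p\cdot p=1,\ p^0>0\},\qquad p\cdot p':=p^0p'^0-\langle\vec p,\vec p\,'\rangle,
\]
be the hyperbolic space, with origin $o=(1,0)$, so that $p\cdot p'=\cosh\dist(p,p')$. Fix $d\ge3$ and $\beta>0$. Given a finite set $\La\subset\Z^d$ and $\xi\in\HH^{\Z^d}$, the hyperbolic sigma model is the probability measure
\begin{equation}\label{;model}
 \mu_\La^\xi(d\si)=\frac1{Z_\La^\xi}e^{-H(\si)}\prod_{i\in\La}d\si_i,\qquad H(\si)=\beta\sum_{ij\in E_\La}\si_i\cdot\si_j .
\end{equation}
Here $\si=\xi$ off $\La$, $E_\La$ is the set of edges meeting $\La$, and $d\si_i$ is the Riemannian volume. We write $\mu_{L,h}$ for the same model on the torus $(\Z/L\Z)^d$, with $h\sum_i\si_i^0$, $h>0$, added to the energy. The model goes back to Wegner's theory of disordered conductors \cite{weg}. We refer to \cite{dns} for the physics literature, and to the survey \cite{bh} for its relatives and their links with reinforced walks and random forests. Spencer and Zirnbauer \cite{sz} proved that for $n=2$ and $\beta\ge3/2$ the second moment of $\si_i^0$ stays bounded when $hL^d\ge1$, so that the symmetry is spontaneously broken. The restriction on $\beta$ was later removed (see \cite{spe,bh}).

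Their reasoning is based on horospherical coordinates. For $b\in\{1,\dots,n\}$ and either sign, define $(t,s)\in\R\times\R^{n-1}$ by
\begin{equation}\label{;chart}
 e^t=p^0\pm p^b,\qquad s^a=e^{-t}p^a\quad(a\ne0,b).
\end{equation}
We call these the $2n$ \emph{charts}; if none is specified, $b=n$ and the sign is $+$. In each chart
\begin{equation}\label{;horo}
 p\cdot p'=\cosh(t-t')+\tfrac12e^{t+t'}|s-s'|^2,\qquad dp=e^{(n-1)t}\,dt\,ds .
\end{equation}
Thus, given $t_i=t(\si_i)$, the field $s_i=s(\si_i)$ is a Gaussian free field for the operator
\[
 (\cL_tw)_i=\sum_{j\sim i}c_{ij}(w_i-w_j),\qquad c_{ij}:=\beta e^{t_i+t_j},
\]
while the marginal law of $t$ is log-concave.

Two questions about large scales remained. The first is posed at the end of \cite[Section~1]{sz}: find sharp off-diagonal bounds for the averaged Green function of $\cL_t$, which is not uniformly elliptic. A Goldstone mode should make it decay like $|x|^{2-d}$. The second is whether the continuum sigma model, that is, the Dirichlet energy of maps into $\HH$, is the macroscopic free energy of \eqref{;model} at a fixed temperature. We answer both, for all $\beta>0$.

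By a \emph{pure phase} we mean a shift-invariant ergodic Gibbs measure for \eqref{;model} under which $\si_0^0$ is square integrable. An \emph{observable} is a continuous function of finitely many spins which is bounded by a polynomial in the $\si_i^0$.

\begin{thm}\label{;tm1}
There is a constant $m\ge1$ such that for every $p\in\HH$, exactly one pure phase $\mu_p$ satisfies $\mu_p[\si_0]=mp$. There are no other pure phases. All observables $F$ are $\mu_p$-integrable, and $\mu_{L,h}[F]\to\mu_o[F]$ as $h\to0$ and $hL^d\to\infty$.
\end{thm}

Let $\pr$ be the law of $t$ under $\mu_o$, let $\theta_i$ be the shifts, and let $e_1,\dots,e_d$ be the unit vectors. We define the \emph{stiffness} as the effective conductance
\begin{equation}\label{;rho}
 \rho:=\inf_F\int\sum_{k=1}^dc_{0e_k}\bigl(\delta_{k1}+F\circ\theta_{e_k}-F\bigr)^2\,d\pr\in(0,\infty),
\end{equation}
where $F$ runs over bounded measurable functions of $t$.

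Let $D\subset\R^d$ be a bounded Lipschitz domain and $\vp:\R^d\to\HH$ a Lipschitz map. Among bounded $H^1$ maps $D\to\HH$ with trace $\vp$, the energy
\[
 \cD(u)=\frac12\int_D|du|^2\,dx,\qquad |du|^2=-\sum_k\partial_ku\cdot\partial_ku,
\]
has a unique minimizer, and it is smooth in $D$ (see \cite{hkw,jk}). We call it \emph{the harmonic map}. Put $\La_N=ND\cap\Z^d$, and let $\mu_N^\vp$ and $Z_N^\vp$ be the measure and the partition function in $\La_N$ with $\xi_i=\vp(i/N)$. Our main result is the following.

\begin{thm}\label{;tm2}
Let $u$ be the harmonic map with boundary values $\vp$.
\begin{enumerate}[(i)]
\item For every observable $F$ and every $f\in C(\overline D)$,
\[
 \lim_{N\to\infty}\mu_N^\vp\biggl[\,\Bigl|N^{-d}\sum_{i\in\La_N}f(i/N)F(\theta_i\si)-\int_Df(x)\,\mu_{u(x)}[F]\,dx\Bigr|\,\biggr]=0 .
\]
In particular, the macroscopic magnetization is $m\,u(x)$.
\item We have
\[
 \lim_{N\to\infty}N^{2-d}\log\bigl(Z_N^\vp/Z_N^o\bigr)=-\rho\,\cD(u).
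\]
\end{enumerate}
\end{thm}

\begin{rem}
(1) For fields with values in a vector space, macroscopic variational principles are known from \cite{fs,dgi,kl}. There the symmetry is abelian and the free energy has order $N^d$. In (ii) we identify a term of order $N^{d-2}$, which is smaller than the surface terms of either partition function.

\noindent
(2) For spherical targets, Garban and de Montgolfier \cite{gm} recently transferred regularity estimates for lattice harmonic maps to Gibbs measures as $\beta\to\infty$. We know of no earlier derivation of harmonic maps from a short-range model with non-abelian symmetry at fixed temperature.
\end{rem}

Let $G$ be the Green function of $-\Delta$ on $\Z^d$. It is asymptotic to the fundamental solution $\Gamma(x)=\mathrm{const}\,|x|^{2-d}$ of $-\Delta$ in $\R^d$. Let $G_t$ be the Green function of $\cL_t$ on $\Z^d$.

\begin{thm}\label{;tm3}
As $|x|\to\infty$, the ratio $G_t(0,x)/G(x)$ converges to $1/\rho$ in $L^r(\pr)$ for every $r<\infty$. Moreover, for $1\le a\le n$,
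\[
 \mu_o[\si_0^a\si_x^a]=\frac{m^2}{\rho}\,G(x)\,(1+o(1)).
\]
\end{thm}

The averaged Green function considered in \cite[(1.14)]{sz} is, up to normalization, $\mu_{L,h}[s_0^1s_x^1]$. As $h\to0$ and $hL^d\to\infty$, it converges to $\mu_o[s^1_0s^1_x]=\int G_t(0,x)\,d\pr$, which by Theorem~\ref{;tm3} is asymptotic to $G(x)/\rho$. For the supersymmetric model $\HH^{2|2}$ at low temperature, diffusive bounds in the sense of quadratic forms were obtained in \cite{dsz}.

The harmonic map equation is nonlinear, whereas the conditional Gaussian structure only yields a linear equation for $s$. The next proposition shows that the linear equations suffice once the chart is allowed to vary.

\begin{prop}\label{;pkey}
Let $u:D\to\HH$ be a bounded $H^1$ map with trace $\vp$. If
\begin{equation}\label{;lin}
 \dv\bigl(e^{2t(u)}\nabla s(u)\bigr)=0
\end{equation}
holds weakly in each of the $2n$ charts, then $u$ is the harmonic map.
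\end{prop}

Rotating a nonlinear coordinate into a conditionally Gaussian one is also the idea behind the geometric proof of Bougerol's identity in \cite{ag}. Homogenization was applied to gradient fields in \cite{ns}, and to Gaussian mixtures in \cite{bsp}.

The paper is organized as follows. Section~\ref{;prfs} contains the proofs of Proposition~\ref{;pkey} and of the three theorems. In Section~\ref{;related} we deduce a Gaussian free field limit and the inequality $\rho\ge\beta$, and in Section~\ref{;cr} we comment on what is left open. Two homogenization lemmas are proved in the appendix.

Throughout, $\ex$ denotes expectation and $\Ent$ relative entropy. Constants $C$ may change from line to line and do not depend on the volume. We write $\nabla_kw(i)=w_{i+e_k}-w_i$, $c_k(i)=c_{i,i+e_k}$ and $\|\nabla w\|^2=\sum_{i,k}|\nabla_kw(i)|^2$. The average of $w$ over $Q_\ell=\{-\ell,\dots,\ell\}^d$ is denoted by $[w]_\ell$. At scale $N$, a lattice function is identified with the step function $w(\lfloor Nx\rfloor)$; the theorems of Poincar\'e and Rellich apply to it through multilinear interpolation.

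\section{Proofs}\label{;prfs}

We use two standard inequalities. Let $P\propto e^{-U(x)}dx$ with $U''\ge K^{-1}$ for a constant positive definite matrix $K$. The Brascamp--Lieb inequality \cite{bl} states that $\Var_PF\le P[\langle\nabla F,K\nabla F\rangle]$. Talagrand's inequality (see \cite{ov}) states that any $P'$ admits a coupling $(x,x')$ with $P$ such that
\begin{equation}\label{;tal}
 \ex\langle x-x',K^{-1}(x-x')\rangle\le2\Ent(P'|P).
\end{equation}

\subsection{Proof of Proposition~\ref{;pkey}}

\begin{proof}[Proof of Proposition~\ref{;pkey}]
For $0\le\alpha,\gamma\le n$, put $j^{\alpha\gamma}=u^\alpha\nabla u^\gamma-u^\gamma\nabla u^\alpha$. In the chart \eqref{;chart},
\begin{equation}\label{;cur}
 e^{2t(u)}\nabla s^a(u)=j^{0a}\pm j^{ba}.
\end{equation}
Since $n\ge2$, the equations \eqref{;lin} say precisely that $\dv j^{\alpha\gamma}=0$ for all $\alpha,\gamma$. The harmonic map $v$ obeys these conservation laws too, as one sees by varying it with $x$-dependent isometries (cf.\ \cite{hel}).

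It remains to run the usual uniqueness argument. Let $\psi\in H_0^1\cap L^\infty(D;\R^{1+n})$. We test the conservation laws with $u_\alpha\psi_\gamma$, indices being lowered by the Lorentz form, and sum. As $u\cdot\partial_ku=0$, this gives
\[
 \int_D\Bigl(\sum_k\partial_ku\cdot\partial_k\psi+|du|^2\,u\cdot\psi\Bigr)dx=0.
\]
Let $W=u\cdot v\ge1$, so that $W-1\in H^1_0$. Take $\psi=(W-1)v$, and add the identity with $u$ and $v$ exchanged:
\[
 \int_D|\nabla W|^2dx+\int_D(W-1)\Bigl(2\sum_k\partial_ku\cdot\partial_kv+W\bigl(|du|^2+|dv|^2\bigr)\Bigr)dx=0.
\]
Tangent vectors $Y$ at $p$ and $Y'$ at $p'$ satisfy $|Y\cdot Y'|\le(p\cdot p')|Y||Y'|$, as is checked by taking $p=o$. Hence both integrands are nonnegative, and $W=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{;tm1}}

We begin with a priori bounds. For a unit vector $\omega\in\R^n$, introduce coordinates $\tau=\tau^\omega(p)\in\R$ and $y\perp\omega$ by
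\[
 p=(\kappa\cosh\tau,\ \kappa\sinh\tau\,\omega+y),\qquad\kappa=\sqrt{1+|y|^2}.
\]
Then
\begin{equation}\label{;fermi}
 p\cdot p'=\kappa\kappa'\cosh(\tau-\tau')-\langle y,y'\rangle,\qquad dp=d\tau\,dy,
\end{equation}
and $\sup_\omega|\tau^\omega(p)|=\dist(o,p)$.

For $\mu_\La^\xi$, let $K$ be the inverse of $-\beta\Delta$ with zero boundary condition, so that $K(i,j)\le G(i-j)/\beta$. For $\mu_{L,h}$, let $K=(h-\beta\Delta)^{-1}$. Its Fourier series shows that $K(i,j)\to G(i-j)/\beta$ as $h\to0$ and $hL^d\to\infty$.

\begin{lem}\label{;lmom}
Let $\nu$ be $\mu_\La^\xi$ with $\dist(o,\xi_i)\le R$ for all $i$, or $\mu_{L,h}$ with $R=0$. For every finitely supported probability vector $f$ and every $\la\in\R$,
\begin{equation}\label{;subg}
 \nu\Bigl[\exp\Bigl(\la\sum_if_i\tau^\omega(\si_i)\Bigr)\Bigr]\le\exp\Bigl(|\la|R+\frac{\la^2}2\langle f,Kf\rangle\Bigr).
\end{equation}
Each moment of $\si_i^0$ is bounded in terms of $R$ and an upper bound on $K(i,i)$.
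\end{lem}

\begin{proof}
Condition on all $y_i$. By \eqref{;fermi}, the field $\tau$ has the energy $\beta\sum\kappa_i\kappa_j\cosh(\tau_i-\tau_j)$, to which $h\sum\kappa_i\cosh\tau_i$ is added on the torus. Since $\kappa_i\ge1$, the Hessian is at least $K^{-1}$.

On the torus the conditional mean of $\tau_i$ is zero. In $\La$ it is increasing in the boundary values of $\tau$, by the FKG inequality \cite{pre}, and by symmetry it equals $\pm R$ when they all equal $\pm R$. So it lies in $[-R,R]$. The Brascamp--Lieb inequality, applied to the exponentially tilted laws, bounds the second derivative of the conditional log-Laplace transform by $\langle f,Kf\rangle$. This gives \eqref{;subg}.

If the angle between $\omega$ and $\vec p$ is at most $1/p^0$, then
\[
 e^{2\tau^\omega(p)}=\frac{p^0+\langle\vec p,\omega\rangle}{p^0-\langle\vec p,\omega\rangle}\ge\frac{(p^0)^2}2 .
\]
Hence $(p^0)^{\la-n+1}\le C_\la\int e^{\la\tau^\omega(p)}d\omega$ for $\la\ge0$, and the moment bound follows.
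\end{proof}

Since $e^{|t|}\le2p^0$ and $|s|\le2(p^0)^2$, the lemma also bounds all moments of $c_{ij}$, $1/c_{ij}$ and $s_i$.

Next we record what \eqref{;horo} gives in any chart. Under $\mu_\La^\xi$ and given $t$, the components of $s$ are independent and Gaussian. Their covariance $G_t^\La$ is the inverse of $\cL_t$ with zero boundary condition, and their mean $\bar s$ is the $\cL_t$-harmonic extension of $s(\xi)$. The density of $t$ is proportional to $e^{-U(t)-\cE(t)/2}$, where
\begin{align*}
 U(t)&=\beta\sum_{E_\La}\cosh(t_i-t_j)-\frac{n-1}2\log\det G_t^\La-(n-1)\sum_{i\in\La}t_i,\\
 \cE(t)&=\sum_{E_\La}c_{ij}|\bar s_i-\bar s_j|^2 .
\end{align*}
By the matrix-tree theorem, $1/\det G_t^\La$ is a positive combination of exponentials of linear functions of $t$, hence log-convex; this observation is due to Brydges (see \cite{dsz,spe}). Therefore $U''\ge K^{-1}$. The same argument applies to the law of $t$ under $\mu_{L,h}$, if the field is viewed as a coupling to an extra vertex with spin $o$.

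Finally, for finitely supported $f$,
\begin{equation}\label{;thom}
 \|\langle f,G_t^\La f\rangle\|_{L^r}\le\sup_{ij}\|1/c_{ij}\|_{L^r}\,\langle f,Gf\rangle,\qquad r\ge1.
\end{equation}
Indeed, $\langle f,G_t^\La f\rangle$ is the supremum of $2\langle\nabla Gf,\nabla w\rangle-\sum c|\nabla w|^2$ over $w$ supported in $\La$, so it is at most $\sum c^{-1}|\nabla Gf|^2$. The bound passes to $G_t=\lim_{\La\uparrow\Z^d}G_t^\La$. If $f$ is uniform on a box or ball of radius $\ell$, then $\langle f,Gf\rangle\le C\ell^{2-d}$.

\begin{proof}[Proof of Theorem~\ref{;tm1}]
By Lemma~\ref{;lmom}, the measures $\mu_{L,h}$ have limit points as $h\to0$ and $hL^d\to\infty$. These are shift-invariant Gibbs measures with all moments finite. Their ergodic components are Gibbs measures \cite[Chapter~14]{geo}, so there is a pure phase $\nu_*$ with all moments finite. Let $\nu$ be any pure phase.

\emph{Step 1: the law of $t$.} Let $\La=Q_\ell$. Adding the two relative entropies of $\mu_\La^\xi$ and $\mu_\La^o$, and dropping negative terms, we get
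\[
 \Ent(\mu_\La^\xi|\mu_\La^o)\le\beta\sum_{i\in\La,\ j\notin\La,\ i\sim j}\bigl(\mu_\La^\xi[\si_i\cdot o]+\mu_\La^o[\si_i\cdot\xi_j]\bigr).
\]
Average over $\xi$ with law $\nu$. By convexity and Lemma~\ref{;lmom}, the restriction of $\nu$ to $\La$ has entropy $O(\ell^{d-1})$ relative to $\mu_\La^o$. The same holds for $\nu_*$, and for the marginals of $t$.

By \eqref{;tal}, the fields $t$ under $\nu$ and $t^*$ under $\nu_*$ can thus be coupled so that the sum of $\ex|\nabla(t-t^*)|^2$ over the edges inside $\La$ is $O(\ell^{d-1})=o(|\La|)$. By shift invariance, $\nabla t$ and $\nabla t^*$ have the same law. Now $t_i-\nu[t_0]=\lim_\ell(t_i-[t]_\ell)$ is a function of $\nabla t$. Hence $t$ has the law of $t^*$ plus a constant.

\emph{Step 2: the law of $s$.} Let $\cF_\La$ be generated by $t$ and $\{s_j\}_{j\notin\La}$. As $\La\uparrow\Z^d$, the backward martingale $\nu[s|\cF_\La]$ converges to a stationary $\cL_t$-harmonic field $z$. By Jensen's inequality and \eqref{;horo},
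\[
 \nu[c_k(0)|\nabla_kz(0)|^2]\le2\beta\,\nu[\si_0\cdot\si_{e_k}]<\infty .
\]
Lemma~\ref{;lcell}\,(i) shows that $\nabla z=0$, so $z\equiv\nu[s_0]$ by ergodicity. Given $t$, the components of $s-\nu[s|\cF_\La]$ are independent centered Gaussian fields with covariance $G_t^\La$. In the limit, $s$ is conditionally Gaussian with mean $\nu[s_0]$ and covariance $G_t$. Thus $\nu$ is determined by $\nu[t_0]$ and $\nu[s_0]$.

The isometries $(t,s)\mapsto(t+T,S+e^{-T}s)$ form a group that acts simply transitively on $\HH$. By the above, the pure phases form a single orbit of this group. Write $\nu[\si_0]=mp$ with $p\in\HH$ and $m\ge1$. Then $m$ is constant along the orbit and $\nu\mapsto p$ is equivariant, hence bijective.

By uniqueness, $g\mu_p=\mu_{gp}$ for every isometry $g$, and $\mu_p$ is invariant under all lattice symmetries. In particular $\pr$ does not depend on the chart, and
\begin{equation}\label{;means}
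 \mu_p[e^{t_0}]=me^{t(p)},\qquad\mu_p[s_0]=s(p),\qquad\mu_p[\tau^\omega(\si_0)]=\tau^\omega(p).
\end{equation}
The first identity holds by linearity, and the other two by reflections fixing $p$.

\emph{Step 3: the order parameter.} A shift-invariant Gibbs measure with finite second moment is a mixture of the $\mu_p$. Its \emph{order parameter} is the random point $p=m^{-1}\lim_\ell[\si]_\ell$. Suppose that it is a weak limit of randomly shifted measures as in Lemma~\ref{;lmom}, with $h\to0$ and $hL^d\to\infty$ in the periodic case. Apply \eqref{;subg} with $f$ uniform on $Q_\ell$, pass to the limit, and let $\ell\to\infty$. By Fatou's lemma and \eqref{;means}, $\ex e^{\la\tau^\omega(p)}\le e^{|\la|R}$ for all $\la$ and $\omega$. Consequently
\begin{equation}\label{;range}
 \dist(o,p)\le R\quad\text{a.s.}
\end{equation}
With $R=0$, this shows that every limit point of $\mu_{L,h}$ is $\mu_o$. Observables are uniformly integrable by Lemma~\ref{;lmom}.
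\end{proof}

\subsection{Proof of Theorem~\ref{;tm2}}

We may assume that $\vp=o$ outside a bounded set. Let $R=\sup\dist(o,\vp)$. The constants below depend on $\vp$ only through that set, $R$ and the Lipschitz constant. The following lemma controls the field on all scales between $1$ and $N$.

\begin{lem}\label{;lcoup}
In each chart, $\mu_N^\vp[\cE(t)]\le CN^{d-2}$. Moreover, there is a coupling of $\si$ with law $\mu_N^\vp$ and $\hat\si$ with law $\mu_N^o$ such that $\phi^N:=t(\si)-t(\hat\si)$ satisfies
\[
 \ex\|\nabla\phi^N\|^2\le CN^{d-2}.
\]
\end{lem}

\begin{proof}
Write $\La=\La_N$ and $\zeta_i=t(\xi_i)$, and let $\xi'_i$ be the point with coordinates $(\zeta_i,0)$. Let $P$ and $P'$ be the laws of $t$ under $\mu_\La^\xi$ and $\mu_\La^{\xi'}$. Then $P'\propto e^{-U}$ and $P\propto e^{-\cE/2}P'$, whence by Jensen's inequality
\begin{equation}\label{;ent1}
 \Ent(P|P')+\tfrac12P[\cE]=-\log P'[e^{-\cE/2}]\le\tfrac12P'[\cE]\le CN^{d-2}.
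\end{equation}
For the last bound we used $s(\xi)$ as a competitor for $\bar s$, and Lemma~\ref{;lmom}.

Let $\Phi$ act on the spin at $i$ by the isometry $(t,s)\mapsto(t+\zeta_i,e^{-\zeta_i}s)$, which sends $o$ to $\xi'_i$. Choose $\omega$ so that $e^t=p^0+\langle\vec p,\omega\rangle$. Then $\Phi$ adds $\zeta_i$ to $\tau_i$ and fixes $y_i$. It preserves volume, so
\[
 \Ent(\Phi\mu_\La^o|\mu_\La^{\xi'})=\mu_\La^o[H(\Phi\si)-H(\si)]+\log\bigl(Z_\La^{\xi'}/Z_\La^o\bigr).
\]
By \eqref{;fermi} and the symmetry $\tau\mapsto-\tau$, the first term equals
\[
 \beta\sum_{E_\La}\mu_\La^o[\kappa_i\kappa_j\cosh(\tau_i-\tau_j)]\bigl(\cosh(\zeta_i-\zeta_j)-1\bigr)\le CN^{d-2}.
\]
The second term is not positive. Indeed, for fixed $y$, the integral over $\tau$ with boundary values $\la\zeta$ is even in $\la$, and log-concave in $\la$ by Pr\'ekopa's theorem (see \cite{bl}). So it is maximal at $\la=0$.

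Thus the law of $t(\hat\si)+\zeta$ also has entropy at most $CN^{d-2}$ relative to $P'$. Using \eqref{;tal}, we couple both it and $P$ with one field of law $P'$. Since $\|\nabla\zeta\|^2\le CN^{d-2}$, the triangle inequality gives the claimed bound. The remaining coordinates are sampled from their conditional laws.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{;tm2}\,(i)]
Realize the couplings for all $2n$ charts with the same $\si$, and write $\bar s^N$ for $\bar s$. Let $B$ be a ball containing $\overline D$. Let $\Xi_N$ be the collection, over all charts, of the step functions $\phi^N$ and $\bar s^N$, viewed in $L^1(B)$. Off $\La_N$ they are equal to $t(\xi)$ and $s(\xi)$. By Lemma~\ref{;lcoup} and H\"older's inequality, $N\nabla\phi^N$ is bounded in $L^2$ and $N\nabla\bar s^N$ in $L^{3/2}$, jointly in space and in the randomness. So $\Xi_N$ is tight by Rellich's theorem.

Let $I_N$ be uniform on $\La_N$ and independent of everything else. Along a subsequence of any given subsequence,
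\[
 (\Xi_N,\ I_N/N,\ \theta_{I_N}\si,\ \theta_{I_N}\hat\si)\longrightarrow(\Xi,X,\si,\hat\si)\quad\text{in law},
\]
with one $\hat\si$ for each chart. Denote the components of $\Xi$ by $\phi$ and $\bar s$. Then $\phi\in H^1(B)$, and $\phi=t(\vp)$ a.e.\ outside $D$. The point $X$ is uniform on $D$ and independent of $\Xi$. The limits $\si$ and $\hat\si$ have shift-invariant Gibbs laws with all moments finite. By \eqref{;range}, $\hat\si$ has the law $\mu_o$, and the order parameter $p$ of $\si$ satisfies $\dist(o,p)\le R$.

We claim that in every chart
\begin{equation}\label{;ident}
 t(p)=\phi(X),\qquad s(p)=\bar s(X)\quad\text{a.s.}
\end{equation}
Fix $j\in\Z^d$. By the gradient bound, $\phi^N_{I_N+j}$ differs in mean by at most $C\ve+o(1)$ from the mollification of the step function $\phi^N$ at scale $\ve$, evaluated at $I_N/N$. The latter is a continuous function of $(\Xi_N,I_N/N)$. Letting $N\to\infty$ and then $\ve\to0$, we find that $\phi^N_{I_N+j}\to\phi(X)$ jointly with the other variables. Likewise $\bar s^N_{I_N+j}\to\bar s(X)$. Hence
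\begin{equation}\label{;shift}
 t(\si_j)=\phi(X)+t(\hat\si_j)\quad\text{for all }j.
\end{equation}
We exponentiate, average over $j$ and use \eqref{;means} to get the first identity in \eqref{;ident}. Next, given $t$, the field $s-\bar s^N$ has covariance $G_t^{\La_N}$. So \eqref{;thom} and Fatou's lemma yield $\ex|[s]_\ell-\bar s(X)|^2\le C\ell^{2-d}$ in the limit. Letting $\ell\to\infty$ proves the second identity.

A point $p$ is a linear function of the $2n$ numbers $e^{t(p)}$. Apply this linear function to the $2n$ functions $e^{\phi(x)}$ and call the result $u(x)$. By \eqref{;ident}, $p=u(X)$. Since $X$ is uniform and independent of $\Xi$, it follows that almost surely $u$ is a bounded $H^1$ map into $\HH$ with trace $\vp$, and that $t(u)=\phi$ and $s(u)=\bar s$ in $D$ in every chart.

By \eqref{;shift}, Lemma~\ref{;lhom} applies to $w^N=\bar s^{N,a}$ with $T=\phi$. For $f\in C_c^\infty(D)$ and bounded continuous $\Psi$, it gives
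\begin{equation}\label{;flux}
 \ex\Bigl[\Psi(\Xi_N)N^{1-d}\sum_if(i/N)c_k(i)\nabla_k\bar s^N(i)\Bigr]\to\rho\,\ex\Bigl[\Psi(\Xi)\int_Df\,e^{2t(u)}\partial_ks(u)\,dx\Bigr].
\end{equation}
Replace $f$ by $\partial_kf$ and sum over $k$. The left-hand side then tends to zero, because $\cL_t\bar s^N=0$ in $\La_N$. As $\Psi$ and $f$ are arbitrary, \eqref{;lin} holds almost surely in every chart. By Proposition~\ref{;pkey}, $u$ is the harmonic map; in particular it is deterministic.

Let $F$ be a bounded observable and $F_\ell=|Q_\ell|^{-1}\sum_{j\in Q_\ell}F\circ\theta_j$. Replacing $F(\theta_i\si)$ by $F_\ell(\theta_i\si)$ in the sum in (i) causes an error $o(1)$. The function $x\mapsto\mu_{u(x)}[F]$ is bounded and continuous in $D$. So along our subsequence the upper limit of the expression in (i) is at most
\[
 C\,\ex\bigl|F_\ell(\si)-\mu_{u(X)}[F]\bigr|.
\]
This tends to zero as $\ell\to\infty$, by the ergodic theorem and $p=u(X)$. Unbounded observables are handled by truncation and Lemma~\ref{;lmom}.
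\end{proof}

\begin{proof}[Proof of Theorem~\ref{;tm2}\,(ii)]
On the edges of $E_{\La_N}$ define
\[
 J_k^{\alpha\gamma}(i)=\beta N\,\mu_N^\vp\bigl[\si_i^\alpha\si_{i+e_k}^\gamma-\si_i^\gamma\si_{i+e_k}^\alpha\bigr],
\]
and put $J=0$ elsewhere. The lattice counterpart of \eqref{;cur} is
\[
 J_k^{0a}\pm J_k^{ba}=N\mu_N^\vp[c_k\nabla_ks^a]=N\mu_N^\vp[c_k\nabla_k\bar s^{N,a}].
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{;lcoup}, the step functions $J$ are bounded in $L^2(\R^d)$. By \eqref{;flux} with $\Psi=1$ and \eqref{;cur}, they converge weakly:
\begin{equation}\label{;weak}
 J^{\alpha\gamma}\rightharpoonup\rho\,(u^\alpha\nabla u^\gamma-u^\gamma\nabla u^\alpha)\,\mathbf 1_D .
\end{equation}

Let $A(x)$ be the infinitesimal boost with $e^{A(x)}o=\vp(x)$. It is Lipschitz in $x$, and $p\cdot Ap'$ is antisymmetric in $(p,p')$. For $0\le\la\le1$, put $\vp_\la=e^{\la A}o$, and let $u_\la$ be the corresponding harmonic map. In $Z_N^{\vp_\la}$ we substitute $e^{\la A(i/N)}\si_i$ for $\si_i$, differentiate, and undo the substitution. This gives
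\[
 \frac d{d\la}\log Z_N^{\vp_\la}=-\beta\sum_{ij\in E_{\La_N}}\mu_N^{\vp_\la}\bigl[\si_i\cdot\bigl(A(j/N)-A(i/N)\bigr)\si_j\bigr].
\]
The difference quotients of $A$ converge boundedly and a.e.\ to its partial derivatives. Hence by \eqref{;weak},
\begin{equation}\label{;der}
 N^{2-d}\frac d{d\la}\log Z_N^{\vp_\la}\to-\rho\int_D\sum_ku_\la\cdot(\partial_kA)\,\partial_ku_\la\,dx,
\end{equation}
and the left-hand side is bounded uniformly in $N$ and $\la$.

On the other hand, for any bounded $H^1$ map $v$ and $v_\ve=e^{\ve A}v$,
\[
 \frac d{d\ve}\cD(v_\ve)=\int_D\sum_kv_\ve\cdot(\partial_kA)\,\partial_kv_\ve\,dx .
\]
By minimality, $\cD(u_{\la+\ve})\le\cD(e^{\ve A}u_\la)$, with equality at $\ve=0$. The maps $u_\la$ have uniformly bounded range and energy. So $\la\mapsto\cD(u_\la)$ is Lipschitz, and wherever it is differentiable, its derivative is the integral in \eqref{;der}. Integrating \eqref{;der} over $[0,1]$ completes the proof.
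\end{proof}

\subsection{Proof of Theorem~\ref{;tm3}}

We need two deterministic estimates of Andres, Deuschel and Slowik \cite[Section~3.1 and Theorem~1.3]{ads}; see also \cite{bs} for the first. Let $B(y,R)$ be the ball in the graph distance. Let $\cM(y,R)$ be the maximum of $1$ and the product of the averaged $\ell^{2d}$ norms of $\sum_{j\sim i}c_{ij}$ and $\sum_{j\sim i}1/c_{ij}$ over $i\in B(y,R)$. If $v>0$ and $\cL_tv=0$ on $B(y,R)$, then with $\cM=\cM(y,R)$ and $C=C(d)$,
\begin{align}
 \max_{B(y,R/2)}v&\le C\cM^C\,|B(y,R)|^{-1}\sum_{B(y,R)}v,\label{;mv}\\
 \max_{B(y,R/2)}v&\le C\exp(C\cM^C)\min_{B(y,R/2)}v.\label{;har}
\end{align}
Under $\pr$, each moment of $\cM(y,R)$ is bounded uniformly in $y$ and $R$. By stationarity and the ergodic theorem, there is $M_0$ such that $\sup_y\pr(\cM(y,R)>M_0)\to0$ as $R\to\infty$.

A local limit theorem for Green functions along fixed rays is given in \cite{ads}. We need moment bounds and uniformity in the direction, so we include the argument.

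\begin{proof}[Proof of Theorem~\ref{;tm3}]
\emph{Step 1: moments.} Let $|x|$ be large and $R=|x|/4$. Let $G^*$ be the maximum of $G_t$ over $B(0,R/2)\times B(x,R/2)$. Applying \eqref{;mv} in both variables, we get
\[
 G^*\le C\cM(0,R)^C\cM(x,R)^C\langle f_0,G_tf_x\rangle,
\]
where $f_y$ is the uniform probability vector on $B(y,R)$. By the Cauchy--Schwarz inequality and \eqref{;thom}, $\|G^*\|_{L^r}\le C_r|x|^{2-d}$. Using \eqref{;thom} directly for bounded $x$, we obtain
\begin{equation}\label{;gmom}
 \|G_t(0,x)\|_{L^r}\le C_r(1+|x|)^{2-d},\qquad x\in\Z^d.
\end{equation}

\emph{Step 2: weak convergence.} For $f\in C_c^\infty(\R^d)$, put $f_N=f(\cdot/N)$ and $w^N=N^{-2}G_tf_N$. By \eqref{;thom} and \eqref{;gmom},
\[
 \ex\sum c|\nabla w^N|^2\le CN^{d-2},\qquad\ex|w_i^N|\le C(1+|i|/N)^{2-d}.
\]
So the step functions $w^N$ are tight in $L^1_{\rm loc}(\R^d)$. Apply Lemma~\ref{;lhom} with $\Xi_N=w^N$, $T=0$ and $D$ any ball. It shows that every limit $w$ solves $-\rho\Delta w=f$ almost surely. The harmonic function $w-\Gamma*f/\rho$ vanishes, since its averages over large balls tend to zero in mean. Hence for $f,f'\in C_c^\infty(\R^d)$,
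\begin{equation}\label{;form}
 N^{-d-2}\langle f'_N,G_tf_N\rangle\to\frac1\rho\iint f'(y)\Gamma(y-z)f(z)\,dy\,dz\quad\text{in probability.}
\end{equation}

\emph{Step 3: pointwise convergence.} It suffices to treat sequences along which $x/|x|$ has a limit $x_*$. Put $N=\lceil|x|\rceil$. When $\cM(y,R'/2)\le M_0$, apply \eqref{;har} to $v-\min v$ and $\max v-v$. This shows that the oscillation of a harmonic function $v$ on $B(y,R'/4)$ is at most $\vartheta$ times its oscillation on $B(y,R')$, with a constant $\vartheta<1$.

Fix an integer $k$ and iterate $k$ times around $0$ and around $x$. With probability tending to one, the oscillation of $G_t$ on $B(0,4^{-k}R/2)\times B(x,4^{-k}R/2)$ is at most $2\vartheta^kG^*$. In \eqref{;form}, take for $f'$ and $f$ probability densities supported so close to $0$ and $x_*$ that $f'_N$ and $f_N$ are supported in these two balls. Since $N^{d-2}G^*$ is tight, letting $N\to\infty$ and then $k\to\infty$ gives
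\[
 N^{d-2}G_t(0,x)\to\Gamma(x_*)/\rho\quad\text{in probability.}
\]
Together with \eqref{;gmom}, this is the first assertion.

\emph{Step 4: decorrelation.} Put $S(x)=\mu_o[e^{t_0+t_x}]$. Apply the Brascamp--Lieb inequality to the law of $t$ under $\mu_{L,h}$, and pass to the limit by Theorem~\ref{;tm1}. For finitely supported $f$ we obtain
\[
 \Var_{\mu_o}\Bigl(\sum_if_ie^{t_i}\Bigr)\le\frac1\beta\sum_{i,j}f_if_j\,G(i-j)S(i-j).
\]
Now $G$ is the Fourier transform of an integrable function and $S$ that of a finite measure, so $GS$ is the Fourier transform of an integrable function. The spectral measure of $e^{t_i}-m$ is therefore absolutely continuous. By the Riemann--Lebesgue lemma,
\begin{equation}\label{;mix}
 S(x)\to m^2\quad(|x|\to\infty).
\end{equation}
Finally, $\si^1=e^ts^1$ and $\mu_o$ is invariant under rotations about $o$. Hence
\[
 \mu_o[\si_0^a\si_x^a]=\mu_o[\si_0^1\si_x^1]=\mu_o[e^{t_0+t_x}G_t(0,x)],
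\]
and the second assertion follows from the first and \eqref{;mix}.
\end{proof}

\section{Some related results}\label{;related}

\subsection{Convergence to the Gaussian free field}

\begin{prop}\label{;pgff}
For $f^1,\dots,f^n\in C_c^\infty(\R^d)$, put $Y_N^a=N^{-(d+2)/2}\sum_if^a(i/N)\si_i^a$. Under $\mu_o$, the vector $(Y_N^1,\dots,Y_N^n)$ converges in law to a vector of independent centered Gaussian variables with variances
\[
 v^a=\frac{m^2}\rho\iint f^a(y)\Gamma(y-z)f^a(z)\,dy\,dz .
\]
\end{prop}

\begin{proof}
Given $t$, the $Y_N^a$ with $a<n$ are independent centered Gaussian variables with variances $N^{-d-2}\langle f_N^ae^t,G_t(f_N^ae^t)\rangle$. By Theorem~\ref{;tm3} we may replace $G_t$ by $G/\rho$ here, and by \eqref{;mix} we may then replace $e^t$ by $m$. Both errors tend to zero in $L^1$. So these variances converge to $v^a$ in probability.

For the last component, $\si^n=\sinh t-\frac12e^t|s|^2$, and the conditional covariance of $|s_i|^2$ and $|s_j|^2$ is $2(n-1)G_t(i,j)^2$. By \eqref{;gmom},
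\[
 \ex\Var(Y_N^n|t)\le CN^{-2}\sum_{|x|\le CN}(1+|x|)^{4-2d}\to0 .
\]
Thus $Y_N^n$ is a function of $t$ up to a negligible error, and is asymptotically independent of the other components. By rotation invariance, it has the law that $Y_N^1$ has for the test function $f^n$.
\end{proof}

\subsection{A lower bound on the stiffness}

Thermal fluctuations never lower the stiffness below its bare value.

\begin{prop}
For every $\beta>0$, we have $\beta\le\rho\le\beta\,\mu_o[e^{t_0+t_{e_1}}]$.
\end{prop}

\begin{proof}
For the upper bound take $F=0$ in \eqref{;rho}. For the lower bound let $\vp(x)$ have the coordinates $(t,s)=(x_1,0)$. Then $u=\vp$ and $\cD(u)=|D|/2$.

We return to the proof of Lemma~\ref{;lcoup}, where now $\zeta_i=i_1/N$ is harmonic on the lattice. Write $\tau=\tau'+\la\zeta$ with $\tau'=0$ off $\La_N$. For fixed $y$, the energy is a convex function of $(\tau',\la)$ plus
\[
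 \frac\beta2\sum_{E_{\La_N}}|\nabla\tau|^2=\frac\beta2\sum_{E_{\La_N}}|\nabla\tau'|^2+\frac{\beta\la^2}2\sum_{E_{\La_N}}|\nabla\zeta|^2 .
\]
Pr\'ekopa's theorem and evenness in $\la$ give
\[
 \log(Z_N^\vp/Z_N^o)\le-\tfrac\beta2N^{d-2}(|D|+o(1)).
\]
It remains to compare this with Theorem~\ref{;tm2}\,(ii).
\end{proof}

\section{Concluding Remarks}\label{;cr}

One constant $\rho$, defined by a linear problem in a single chart, governs both the nonlinear response to the boundary condition and the Goldstone fluctuations. The geometry of $\HH$ enters through the conditional Gaussian structure and the convexity of $U$, neither of which is available for spheres. The assumption $d\ge3$ enters through the finiteness of $G$.

All our limits are qualitative. In particular, Theorem~\ref{;tm3} concerns the state obtained as $h\to0$, and we do not prove off-diagonal bounds that are uniform in $h>0$. It would be natural to complement Theorem~\ref{;tm2} by a large deviation principle at speed $N^{d-2}$, and to derive the harmonic map heat flow from the Langevin dynamics. The latter would also require identifying a mobility coefficient, which the static argument does not provide.

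\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{lem}{0}

The arguments below are of a standard type in stochastic homogenization; see \cite{bfo} for the Liouville property with degenerate coefficients. We give them in full because the environment in Theorem~\ref{;tm2} is stationary only in the limit.

\subsection{Stationary harmonic gradients}

Let $(t,V)$ be jointly stationary, where $V=\{V_k(i)\}$. We call $V$ a \emph{harmonic gradient} if $\ex\sum_kc_k(0)V_k(0)^2<\infty$ and almost surely $V=\nabla w$ for some function $w$ on $\Z^d$ with $\cL_tw=0$.

\begin{lem}\label{;lcell}
Let $V$ be a harmonic gradient, and let $e^{|t_0|}$ have moments of all orders.
\begin{enumerate}[(i)]
\item If $(t,V)$ is ergodic and $\ex V(0)=0$, then $V=0$.
\item Let $\mathcal I$ be the invariant $\si$-field of a stationary system containing $(t,V)$. If $T$ is $\mathcal I$-measurable and $t-T$ has the law $\pr$, then
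\[
 \ex[c_k(0)V_k(0)|\mathcal I]=\rho\,e^{2T}\,\ex[V_k(0)|\mathcal I].
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) By H\"older's inequality, $V(0)\in L^q$ for all $q<2$. Choose $q<2<r<dq/(d-q)$. Put $\tilde w=w-[w]_{2\ell}$, and view $\tilde w/\ell$ as a function on $[-2,2]^d$. By the ergodic theorem, its gradient is a.s.\ bounded in $L^q$ and tends weakly to zero. By the theorems of Poincar\'e and Rellich, $[\,|\tilde w/\ell|^r\,]_{2\ell}\to0$.

Let $\eta$ equal $1$ on $Q_{\ell+1}$, vanish off $Q_{2\ell-1}$, and satisfy $|\nabla\eta|\le C/\ell$. Testing $\cL_t\tilde w=0$ with $\eta^2\tilde w$ gives
\[
 \sum_{ij}c_{ij}(\eta_i\tilde w_i-\eta_j\tilde w_j)^2=\sum_{ij}c_{ij}\,\tilde w_i\tilde w_j(\eta_i-\eta_j)^2 .
\]
By H\"older's inequality and the ergodic theorem for $c^{r/(r-2)}$, the right-hand side is $o(\ell^d)$. So $[\sum_kc_kV_k^2]_\ell\to0$, and $V=0$.

(ii) For the environment $\pr$, let $W^l$ be the element of least norm in the closure of
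\[
 \bigl\{(\delta_{kl}+F\circ\theta_{e_k}-F)_{k\le d};\ F\text{ bounded}\bigr\}
\]
with respect to the norm $(\ex\sum_kc_kW_k^2)^{1/2}$. This norm dominates a multiple of the $L^1$ norm, so the stationary extension of $W^l$ is a gradient with mean $e_l$. By minimality it is a harmonic gradient, and
\[
 \ex[c_kW_k^l]=\ex\sum_{k'}c_{k'}W_{k'}^kW_{k'}^l .
\]
This matrix is invariant under the lattice symmetries, so it equals $\rho\,\delta_{kl}$. The Cauchy--Schwarz inequality gives $\rho\ge1/\ex[1/c_1]>0$.

In almost every ergodic component of the given system, $T$ is constant and $t-T$ has the law $\pr$, because $\pr$ is ergodic. There (i) shows that $V=\sum_l\ex[V_l(0)]\,W^l(t-T)$, and the assertion follows.
\end{proof}

\subsection{Convergence of fluxes}

Let $D$, $\La_N$ and $I_N$ be as in Section~\ref{;prfs}. Let $t^N$ and $w^N$ be random functions on $\Z^d$. Let $\Xi_N$ be a random element of a Polish space, from which the step function $w^N\in L^1(D)$ is recovered by a fixed continuous map. We assume that $I_N$ is independent of $(t^N,w^N,\Xi_N)$.

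\begin{lem}\label{;lhom}
Suppose that each moment of $e^{|t_i^N|}$ is bounded uniformly in $i$ and $N$, and that
\[
 \ex\sum_{i\in\La_N}\sum_kc_k(i)|\nabla_kw^N(i)|^2\le CN^{d-2},\qquad|\cL_{t^N}w^N|\le CN^{-2}\ \text{in }\La_N .
\]
Suppose also that $(\Xi_N,I_N/N,\theta_{I_N}t^N)\to(\Xi,X,t)$ in law, where $t-T(X)$ has the law $\pr$ for a random function $T$ determined by $\Xi$. Let $w$ be the limit of $w^N$ recovered from $\Xi$. Then $w$ is weakly differentiable, and for $f\in C_c^\infty(D)$ and bounded continuous $\Psi$,
\[
 \ex\Bigl[\Psi(\Xi_N)N^{1-d}\sum_if(i/N)c_k(i)\nabla_kw^N(i)\Bigr]\to\rho\,\ex\Bigl[\Psi(\Xi)\int_Df\,e^{2T}\partial_kw\,dx\Bigr].
\]
\end{lem}

\begin{proof}
Put $V^N=N\nabla w^N$. By H\"older's inequality, $V_k^N(I_N)$ and $c_k(I_N)V_k^N(I_N)$ are bounded in $L^{3/2}$, hence uniformly integrable. For fixed $j$, the laws of $I_N$ and $I_N+j$ are at total variation distance $o(1)$. So along a subsequence $\theta_{I_N}V^N$ converges in law to some $V$, jointly with the other variables. The law of $(\Xi,X,t,V)$ is invariant under the shifts acting on $(t,V)$ alone, and $X$ is uniform on $D$ and independent of $\Xi$.

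The field $V$ is a harmonic gradient. Indeed, it is curl-free, it has finite energy by Fatou's lemma, and the divergence of $cV^N$ is $O(1/N)$. Summing by parts and passing to the limit, we find
\[
 |D|\,\ex[\Psi(\Xi)f(X)V_k(0)]=-\ex\Bigl[\Psi(\Xi)\int_Dw\,\partial_kf\,dx\Bigr].
\]
As $\Psi$ and $f$ are arbitrary, $w$ is weakly differentiable and $\ex[V_k(0)|\Xi,X]=\partial_kw(X)$. Since $(\Xi,X)$ is invariant, Lemma~\ref{;lcell}\,(ii) gives
\[
 \ex[c_k(0)V_k(0)|\Xi,X]=\rho\,e^{2T(X)}\partial_kw(X).
\]
The expectation in the statement converges along the subsequence to $|D|\,\ex[\Psi(\Xi)f(X)c_k(0)V_k(0)]$. This is the claimed limit, and it does not depend on the subsequence.
\end{proof}

\end{document}
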